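\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cC}{\mathcal C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sk}{\mathsf k}
\newcommand{\sm}{\mathsf m}

\title[Decay of Correlations for Accessible Diffeomorphisms]{Polynomial Decay of Correlations for\\ Accessible Partially Hyperbolic Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

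\begin{document}

\begin{abstract}
We prove that every $C^2$ volume preserving partially hyperbolic diffeomorphism that is \emph{accessible} and \emph{centre bunched} has polynomial decay of correlations for H\"older observables, and is polynomially mixing of all orders. This gives a rate in the ergodicity theorem of Burns and Wilkinson. The centre bundle may have any dimension, it need not be integrable, and nothing is assumed about its Lyapunov exponents. We apply the result to conservative skew-products with arbitrary fibres and to a $C^1$ open and dense set of centre bunched diffeomorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A partially hyperbolic diffeomorphism is accessible if any two points can be joined by finitely many arcs in stable and unstable leaves. Since the work of Brin and Pesin~\cite{BP} and of Grayson, Pugh and Shub~\cite{GPS}, accessibility has been the main route to ergodicity for these systems. Burns and Wilkinson~\cite{BW} proved that a $C^2$ volume preserving, accessible, centre bunched diffeomorphism has the Kolmogorov property, and so is mixing. Their proof rests on density points and gives no rate. Wilkinson~\cite[Section~3]{W10} raised the problem of what accessibility says about the rate of mixing in the absence of other hypotheses, and Tsujii and Zhang~\cite{TZ} recently recalled its difficulty.

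Known rates use further information on the centre. One group of results assumes contraction or expansion on average: see Dolgopyat~\cite{D00} for mostly contracting diffeomorphisms, Alves and Bahsoun~\cite{AB} for skew-products, and DeWitt and Dolgopyat~\cite{DD} for random diffeomorphisms. A second group treats isometric centres, as in Dolgopyat~\cite{D02} and Ceki\'c and Lefeuvre~\cite{CeL}. The result closest to ours is the rapid mixing of accessible compact group extensions in~\cite{D02}. A third group relies on transversality or on a special model. It includes the surface endomorphisms of Castorrini and Liverani~\cite{CL}, the perturbations of three-dimensional Anosov flows of Tsujii and Zhang~\cite{TZ}, and the time changes of homogeneous flows of Dong and Qiao~\cite{DQ}. A neutral centre can also slow mixing down. Mixing compact group extensions can have arbitrarily slow decay~\cite{D02}, and the neutral heterochaos baker map mixes only polynomially~\cite{TT}.

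The purpose of this paper is to show that accessibility and centre bunching always give a rate. Our main result establishes polynomial decay of correlations under these two assumptions, for $C^2$ volume preserving diffeomorphisms in every dimension. It also gives polynomial mixing of all orders, with an exponent that does not depend on the order. The exponent may be small. We do not claim that it is optimal, and we do not decide whether smoother systems always mix exponentially.

Our approach is to evaluate the correlation at time $n$ at an intermediate time, and to split it at a frequency of size about $\exp(n^a)$, with $a<1$. The low frequencies see only about $\exp(n^a)$ cells. A concentration inequality, which we derive from accessibility, shows that so few cells cannot remember the observable at most intermediate times. A high frequency contributes only if it grows from a bounded size and then returns to a bounded size. To exclude this we build a flag of invariant bundles of centre covectors, with conformal quotients. Near the flag, a frequency that has started to grow cannot turn back. Away from the flag the holonomies preserve no measure on directions, and this forces cancellation. No estimate on the convergence of the Lyapunov exponents of the full centre cocycle is needed.

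Several tools are adapted from earlier work. The shadowing sets of Section~\ref{se.hol} are a version of the juliennes of~\cite{GPS,BW}, and the differentiability of centre holonomies goes back to~\cite{PSW}; see also~\cite{S}. Section~\ref{se.low} uses Moser's passage from a Harnack inequality to decay of oscillation, and Azuma's exponential moment argument. The flag is built in the spirit of the continuous amenable reduction of Kalinin and Sadovskaya~\cite{KS}, using a theorem of Avila, Santamaria and Viana~\cite{ASV}. The concatenation of paths in Lemma~\ref{le.holder} follows an idea of~\cite{W13}. Averages along leaves appear in~\cite{L,DQ}, and the study of correlations through the cotangent dynamics in~\cite{FRS,DD,TZ}.

The paper is organised as follows. Section~\ref{se.setup} states the results. Sections~\ref{se.hol} and~\ref{se.low} treat the holonomies and the low frequencies. Section~\ref{se.flag} constructs the flag, Sections~\ref{se.loc} and~\ref{se.high} treat the high frequencies, and Section~\ref{se.DC} completes the proof. Part~\ref{part.app} contains the applications.

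\part{General Theory}

\section{Setup and Main Results}\label{se.setup}

\subsection{Partially Hyperbolic Diffeomorphisms}
Let $M$ be a closed connected Riemannian manifold of dimension $d$, let $m$ be a smooth volume of total mass one, and let $f:M\to M$ be a $C^2$ diffeomorphism that preserves $m$. We make three assumptions.

\begin{itemize}
\item[\textbf{(A1)}] \emph{Partial hyperbolicity.} There are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles and positive continuous functions with $\nu,\hat\nu<1$ and $\nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1}$ such that, for unit vectors $v^*\in E^*$,
\[
|Df v^s|<\nu,\qquad \gamma<|Df v^c|<\hat\gamma^{-1},\qquad \hat\nu^{-1}<|Df v^u|.
\]
\item[\textbf{(A2)}] \emph{Centre bunching.} $\max\{\nu,\hat\nu\}<\gamma\hat\gamma$.
\item[\textbf{(A3)}] \emph{Accessibility.} Any two points are joined by finitely many arcs, each contained in a leaf of the stable foliation $W^s$ or of the unstable foliation $W^u$.
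\end{itemize}
Assumptions (A1) and (A2) are the pointwise conditions of~\cite{BW}. As the inequalities are strict, we take the four functions to be smooth.

\subsection{Main Results}
For $q\in(0,1]$, let $\|\varphi\|_q$ be the sum of the supremum norm and the $q$-H\"older constant of $\varphi:M\to\mathbb R$.

\begin{maintheorem}\label{th.main}
Assume that \textup{(A1)--(A3)} hold. For every $q\in(0,1]$ there is $\beta>0$ with the following property. For every $\ell\ge1$ there is $C>0$ such that, for all $q$-H\"older $\varphi_0,\dots,\varphi_\ell$ and all $n_1,\dots,n_\ell\ge n\ge1$,
\[
\left|\int\varphi_0\prod_{j=1}^\ell\varphi_j\circ f^{n_j}\,dm-\int\varphi_0\,dm\int\prod_{j=1}^\ell\varphi_j\circ f^{n_j}\,dm\right|\le \frac{C}{n^{\beta}}\prod_{j=0}^\ell\|\varphi_j\|_q .
\]
\end{maintheorem}

The case $\ell=1$ is polynomial decay of correlations. Induction on $\ell$ gives the following.

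\begin{maincorollary}\label{co.main}
Under the same assumptions, for all $n_0<n_1<\dots<n_\ell$,
\[
\left|\int\prod_{j=0}^\ell\varphi_j\circ f^{n_j}\,dm-\prod_{j=0}^\ell\int\varphi_j\,dm\right|\le C\Bigl(\min_{j}(n_{j+1}-n_j)\Bigr)^{-\beta}\prod_{j=0}^\ell\|\varphi_j\|_q .
\]
\end{maincorollary}

\subsection{Conventions}
The letters $C$, $c$, $\theta$ denote positive constants that may change from line to line. The assumptions are symmetric under $f\leftrightarrow f^{-1}$, so each statement about $W^s$ has a counterpart for $W^u$, which we use freely. Local leaves have a small fixed radius $\varepsilon$.

We use the following standard facts; see~\cite{BP,Pe,PSW}. The invariant bundles are H\"older. Local leaves are uniformly $C^2$ discs that depend H\"older continuously on the point in the $C^1$ topology. In a foliation box, the conditional measures of $m$ on plaques have a positive H\"older density with respect to leaf volume. We let $\alpha\in(0,q]$ be a small H\"older exponent valid for all these objects. It will be decreased finitely many times.

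Fix finitely many stable and unstable foliation boxes of diameter less than $\varepsilon/10$, each with a compact \emph{core}. We choose them so that, for some $\varepsilon'>0$, every ball of radius $2\varepsilon'$ lies in a stable core and in an unstable core. A \emph{leg} is a pair of points at distance at most $\varepsilon'$ in a stable or unstable leaf. By \cite[Lemma~4.5]{W13}, accessibility implies that any two points are joined by a path with a uniformly bounded number of legs.

We embed $M$ in a Euclidean space and let $\bar f$ be the composition of $f$ with the nearest point projection to $M$. The projections $\pi^*_x$ onto $E^*_x$ act on ambient vectors after orthogonal projection to $T_xM$. For small $v\in T_xM$, we write $x+v$ for the nearby point $y\in M$ such that $y-x$ projects to $v$. Finally, $x_i=f^i(x)$ and $\nu_i=\nu(x_0)\cdots\nu(x_{i-1})$, and similarly for other rate functions.

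\section{Centre Holonomies}\label{se.hol}

\subsection{Linearisation}
For $x'\in W^s_\loc(x)$, set
\[
H^{(i)}_{xx'}=(Df^i|E^c_{x'})^{-1}\,\pi^c_{x_i'}\,Df^i|E^c_x .
\]
Since $\|D\bar f(x_i)-D\bar f(x'_i)\|\le C\nu_i$, assumption (A2) gives
\[
\|H^{(i+1)}_{xx'}-H^{(i)}_{xx'}\|\le C\nu_i/(\gamma_i\hat\gamma_i)\le Ce^{-ci}.
\]
The H\"older norm of $H^{(i)}$ is at most $Ce^{Ci}$. Hence the limit $H_{xx'}:E^c_x\to E^c_{x'}$ is H\"older in $(x,x')$. It satisfies $H_{xx}=I$ and $Df\,H_{xx'}=H_{x_1x_1'}Df$.

By (A1) and (A2) there is a smooth function $\sigma$ with
\[
\max\{\nu/\gamma,\hat\nu\}<\sigma<\min\{\hat\gamma,1\}.
\]
For small $r>0$ put $\varrho=r^\kappa$, and call $k$ \emph{adapted} to $(x,r)$ if $\sigma_k\asymp r/\varrho$. Then $k\asymp\log(1/r)$. We fix $\kappa>0$ so small that the factors $e^{-ck}$ below are at most $\varrho^2$. We say that $y$ \emph{shadows} $x$ if
\[
|y_i-x_i|\le\varepsilon\ \ (0\le i\le k),\qquad |(\pi^s_x+\pi^c_x)(y-x)|\le Cr,\qquad |y_k-x_k|\le C\varrho .
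\]
Let $\psi:[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Define $\omega_x(y)=\psi(|y_k-x_k|/\varrho)$ if $|y_i-x_i|\le\varepsilon$ for all $0\le i\le k$, and $\omega_x(y)=0$ otherwise.

\begin{lemma}\label{le.shadow}
Let $r$ be small and let $k$ be adapted to $(x,r)$.
\begin{enumerate}
\item If $y$ shadows $x$, then $|y_i-x_i|\le Cr/\sigma_i$ for $i\le k$, and $|\pi^u_x(y-x)|\le Cr^{1+\theta}$.
\item Every local unstable leaf centred in $B(x,Cr)$ contains a point that shadows $x$. The integral of $\omega_x$ over the leaf is $Z(x)(1+O(r^\theta))$, where $Z(x)$ is a constant multiple of $\varrho^{\dim E^u}/|\det Df^k|E^u_x|$.
\item Suppose that $y$ shadows $x$, that $x'\in W^s_\loc(x)$ and $y'\in W^s_\loc(y)$, and that $|\pi^s_{x'}(y'-x')|\le Cr$. Then $y'$ shadows $x'$, and
\[
\pi^c_{x'}(y'-x')=H_{xx'}\pi^c_x(y-x)+O(r^{1+\theta}),\qquad \omega_{x'}(y')=\omega_x(y)+O(r^\theta).
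\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\delta_i=y_i-x_i$ and $Y=\max_{i\le k}\sigma_i|\delta_i|/r$. We have
\[
\delta_{i+1}=D\bar f(x_i)\delta_i+O(|\delta_i|^2),
\]
and the component of $\delta_i$ normal to $M$ is $O(|\delta_i|^2)$. Solve this recursion forwards from time $0$ for the stable and centre components, and backwards from time $k$ for the unstable one. By the choice of $\sigma$, each component is at most $(C+C'\varepsilon Y)r/\sigma_i$, where $C'$ depends only on $f$. So $Y\le C$ if $\varepsilon$ is small. In particular $|\delta_i|\le C\varrho$, and
\[
|\pi^u\delta_0|\le C\hat\nu_k\varrho+C\varrho\sum_{i<k}\hat\nu_i\,r/\sigma_i\le Cr^{1+\theta}.
\]

(2) By the graph transform, the leaf contains a point $y$ whose first $k$ iterates stay $\varepsilon$-close to those of $x$ and for which $\pi^u\delta_k=0$. Since the leaf is almost parallel to $E^u_x$, the argument of (1) applies, with $\sigma$ replaced by a slightly larger function. It gives $|\delta_0|\le Cr$ and $|\delta_k|\le C\varrho e^{-ck}$. Thus, up to a relative error $O(r^\theta)$, the $k$-th image of the leaf crosses $B(x_k,\varrho)$ in a flat disc through the centre. By (1), the unstable Jacobian of $f^k$ on the relevant part of the leaf equals its value at $x$ up to a factor $1+O(\varrho^\alpha)$. A change of variables gives the claim.

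(3) Put $\delta'_i=y_i'-x_i'$, $e_i=\delta_i-\delta_i'$ and $Y'=\max_{i\le k}\sigma_i|\delta_i'|/r$. Up to time $k$, the products of the rate functions along the orbits of $x$, $x'$ and $y$ are comparable. Hence $|e_i|\le|x_i-x_i'|+|y_i-y_i'|\le C\varepsilon\nu_i$. Since $\bar f$ is $C^2$,
\[
e_{i+1}=D\bar f(x_i')e_i+O\bigl(\varepsilon\nu_i(|\delta_i|+|\delta_i'|)\bigr).
\]
Solving backwards for the centre component and using $\nu<\gamma\sigma$, we get
\begin{equation}\label{eq.second}
\begin{split}
|\pi^ce_i|&\le C\frac{\gamma_i}{\gamma_k}\nu_k+C\varepsilon(Y+Y')r\sum_{j=i}^{k-1}\frac{\gamma_i}{\gamma_j}\frac{\nu_j}{\sigma_j}\\
&\le \frac{C}{\sigma_i}\bigl(r^{1+\theta}+\varepsilon(Y+Y')r\nu_i\bigr).
\end{split}
\end{equation}
This bounds the centre component of $\delta_i'$. Its stable and unstable components are bounded as in (1), because $|\delta_k'|\le C\varrho$. So $Y'\le C+C'\varepsilon Y'$, and $y'$ shadows $x'$. The estimate for $\omega$ follows from $|e_k|\le C\nu_k\le C\varrho^2$.

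Now take $i=\lfloor c'\log(1/r)\rfloor$ with $c'$ small. Then $\delta_i=D\bar f^i(x)\delta_0+O(r^2e^{Ci})$, and likewise for $\delta_i'$. Apply $(Df^i|E^c_{x'})^{-1}$ to $\pi^ce_i$. The stable and unstable components of $\delta_0$ contribute $O(r\nu_i/\gamma_i)$ and $O(r^{1+\theta}e^{Ci})$. So \eqref{eq.second} gives
\[
|H^{(i)}_{xx'}\pi^c\delta_0-\pi^c\delta_0'|\le C(re^{-ci}+r^{1+\theta}e^{Ci}).
\]
This proves (3), with a smaller $\theta$.
\end{proof}

Applying (2) and (3) to three points of a leaf and letting $r\to0$ gives $H_{x'x''}H_{xx'}=H_{xx''}$. We call the maps $H$, and their compositions along paths, \emph{holonomies}. Note also that, by (1), $\omega_x$ has Lipschitz constant at most $r^{-C}$ on $B(x,Cr)$.

\subsection{Transport of Local Averages}
Let $\sE$ denote conditional expectation on the plaques of a given box, with respect to $m$. An $\alpha$-H\"older function $g$ is \emph{balanced} if it has compact support in one of our boxes and $\sE g=0$. A probability measure $\mu$ has \emph{defect} at most $\eta$ if $|\mu(g)|\le\eta\|g\|_\alpha$ for every balanced $g$.

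Given a compact subset of a box, there is a H\"older function $\zeta\ge0$, compactly supported in the box, with $\sE\zeta=1$ on all plaques that meet the subset. If $g$ is Lipschitz and supported in the core, then $g-\zeta\sE g$ is balanced. Therefore
\begin{equation}\label{eq.compare}
\sE g\le0\quad\Longrightarrow\quad\mu(g)\le C\eta\|g\|_1 .
\end{equation}

An \emph{$r$-test at $x$} is a function $G$ on $T_xM$, supported in the ball of radius $Cr$, with $\Lip(G)\le C/r$. We also regard it as a function on $M$. Its \emph{centre marginal} is the image under $\pi^c_x$ of $G\,dm_x$, where $m_x$ is the Lebesgue measure on $T_xM$ defined by $m$. Put $S(r)=\sup_x r^{-d}\mu(B(x,r))$.

\begin{lemma}\label{le.transport}
Let $\mu$ have defect at most $\eta$ and let $(x,x')$ be a leg. Let $G$ and $G'$ be $r$-tests at $x$ and $x'$ whose centre marginals correspond under $H_{xx'}$. Then
\[
|\mu(G)-\mu(G')|\le C\mathcal E,\qquad\text{where }\mathcal E=r^{d+\theta}S(r)+r^{-C}\eta .
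\]
\end{lemma}

\begin{proof}
Suppose that the leg is stable. Put $G^u(v^s,v^c)=\int G\,dv^u$ and
\[
G^\flat(y)=Z(x)^{-1}\omega_x(y)\,G^u\bigl(\pi^s_x(y-x),\pi^c_x(y-x)\bigr).
\]
Let $\tilde G\ge0$ be an $r$-test equal to $1$ on a sufficiently large ball $B(x,Cr)$. On that ball the plaques are parallel to the corresponding subspace at $x$ up to $O(r^{1+\theta})$, and the conditional densities are constant up to a factor $1+O(r^\theta)$. By Lemma~\ref{le.shadow}(2), on unstable plaques we have $|\sE(G-G^\flat)|\le Cr^\theta\sE\tilde G$. So \eqref{eq.compare} gives $\mu(G)=\mu(G^\flat)+O(\mathcal E)$, and the same holds at $x'$. If $\tilde G^\flat$ is defined with a large multiple of $\varrho$ in place of $\varrho$, the same argument gives $r^\theta\mu(\tilde G^\flat)=O(\mathcal E)$.

Consider a stable plaque that meets the support of $G^\flat$ or of $G'^\flat$. Let $y,y'$ be its points with $\pi^s_x(y-x)=0$ and $\pi^s_{x'}(y'-x')=0$. By Lemma~\ref{le.shadow}(3), they shadow $x$ and $x'$. The main term of $\sE G^\flat$ is a constant times $\omega_x(y)$ times the density of the centre marginal of $G$ at $\pi^c_x(y-x)$. The same holds for $G'^\flat$. By Lemma~\ref{le.shadow}(3) again,
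\[
|\sE(G^\flat-\lambda G'^\flat)|\le Cr^\theta\,\sE\tilde G^\flat,
\]
where $\lambda\asymp1$ depends only on $x,x',r,k$. Thus $\mu(G)=\lambda\mu(G')+O(\mathcal E)$. Taking $\mu=m$ and a standard bump for $G$ shows that $\lambda=1+O(r^\theta)$.
\end{proof}

\subsection{Averaging over Stable Pairs}
Let $\mathcal R=\{(x,x'):x'\in W^s_\loc(x)\}$, with the measure $d\sm=dm(x)\,dm^s_x(x')$, where $m^s_x$ is leaf volume. A \emph{stable kernel} is a H\"older function $\sk$ on $\mathcal R$ supported on pairs at leaf distance at most $\varepsilon/2$.

For a Lipschitz function $G$ on $M\times M$, let $\mathcal A_rG(x,x')$ be the mean of
\[
G(x+v+v^s,\ x'+H_{xx'}v+w^s),\qquad (v,v^s,w^s)\in E^c_x\times E^s_x\times E^s_{x'},
\]
with weight $\psi(|v+v^s|/r)\,\psi(|H_{xx'}v+w^s|/r)$. Let $G^*(x,x')$ be the supremum of $|G|+r|\nabla G|$ over $B(x,Cr)\times B(x',Cr)$.

\begin{lemma}\label{le.average}
For every stable kernel $\sk$,
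\[
\left|\int\sk\,(G-\mathcal A_rG)\,d\sm\right|\le Cr^\theta\int G^*\,d\sm .
\]
\end{lemma}

\begin{proof}
For fixed $k$, the function
\[
\Theta_k(x,x';y,y')=\omega_x(y)\,\psi(|y-x|/r)\,\psi(|y'-x'|/r)
\]
is symmetric in the two pairs. Let $k$ be adapted to $(x,r)$. Integrate first in $y'$, using parts (1) and (3) of Lemma~\ref{le.shadow}, and then in $y$ along unstable plaques, using part (2). This gives
\begin{equation}\label{eq.model}
\int\Theta_k\,G\,d\sm(y,y')=Z_k(x,x')\bigl(\mathcal A_rG(x,x')+O(r^\theta G^*(x,x'))\bigr).
\end{equation}
Here $Z_k$ is the product of $Z(x)$, a power of $r$ and a positive H\"older function of $(x,x')$.

The functions $p_k(x)=\psi(\varrho\sigma_{k+1}/r)-\psi(\varrho\sigma_k/r)$ form a partition of unity of bounded multiplicity, and $k$ is adapted when $p_k(x)\ne0$. On the support of $\Theta_k$, passing from $(x,x')$ to $(y,y')$ changes each of $p_k$, $\sk$ and $\log Z_k$ by $O(r^\theta)$. Multiply \eqref{eq.model} by $\sk p_k/Z_k$, integrate in $(x,x')$ and sum over $k$. On the left, exchange the order of integration and use \eqref{eq.model} with $G=1$ and the pairs interchanged. The left side becomes $\int\sk G\,d\sm$, up to the stated error.
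\end{proof}

\section{Low Frequencies}\label{se.low}

\subsection{Measures with Small Defect}

\begin{proposition}\label{pr.rigid}
If $\mu$ has defect at most $\eta$, then $|\mu(\varphi)-m(\varphi)|\le C\eta^\theta\|\varphi\|_\alpha$.
\end{proposition}

\begin{proof}
We may assume that $\eta$ is small and positive. We use small radii $r\ge r_1=\eta^c$, so that $\mathcal E\le r^{d+\theta}(S(r)+1)$.

By Fubini's theorem, some point $x_*$ satisfies $\mu(B(x_*,Cr))\le C'r^d$. Take any $x$ and an $r$-test $G\ge 1_{B(x,r)}$. Transport $G$ to $x_*$ along a path with a bounded number of legs, using Lemma~\ref{le.transport}. This gives $S(r)\le C+Cr^\theta S(r)$, and so $S(r)\le C$.

Use the H\"older metric in which the splitting is orthogonal. Let $\Gamma_{x,r}$ be the Gaussian probability density on $(T_xM,m_x)$ with covariance $r^2I$, and put $\rho_r(x)=\mu(\Gamma_{x,r})$. We cut all Gaussians off at radius $r\log(1/r)$ and apply Lemma~\ref{le.transport} at that radius. The tails are smaller than any power of $r$, and the logarithmic losses are absorbed by decreasing $\theta$. Note that $\rho_r\le C$.

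Fix $x_*\in M$ and a constant $Q$. Transporting $\Gamma_{x,Qr}$ to $x_*$ gives a Gaussian of covariance $Q^2r^2\Sigma_x$, with $C^{-1}I\le\Sigma_x\le CI$. Choose $Q$ so that $Q^2\Sigma_x\ge2I$. This Gaussian is the convolution of $\Gamma_{x_*,r}$ with the Gaussian law $\mathsf g_x$ of covariance $r^2(Q^2\Sigma_x-I)$. Hence
\[
\rho_{Qr}(x)=\int\rho_r(x_*+v)\,d\mathsf g_x(v)+O(r^\theta).
\]
All the laws $\mathsf g_x$ dominate a fixed positive multiple of $\Gamma_{x_*,r}\,dm_{x_*}$. Therefore
\[
\osc\rho_{Qr}\le(1-c)\osc\rho_r+Cr^\theta.
\]
Iterating from $r_1$ to $r\asymp\sqrt{r_1}$ gives $\osc\rho_r\le C\eta^\theta$. Finally, $\int\varphi\rho_r\,dm=\mu(\varphi)+O(r^\theta\|\varphi\|_\alpha)$. Apply this to $\varphi$ and to the constant $1$.
\end{proof}

\subsection{Concentration}

\begin{proposition}\label{pr.conc}
For every $a\in(0,1)$ there are $c,C>0$ with the following property. If $\|\varphi\|_\alpha\le1$, $m(\varphi)=0$ and $\mathcal S$ is a subset of an interval of $n$ integers, then
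\[
m\Bigl\{\Bigl|\sum_{t\in\mathcal S}\varphi\circ f^t\Bigr|>Cn^{1-c}\Bigr\}\le Ce^{-n^a}.
\]
\end{proposition}

\begin{proof}
Put $L=\lceil\log^2n\rceil$ and $\eta=n^{-b}$, with $b>0$ small. Let $g$ be balanced in an unstable box, with $\|g\|_\alpha\le1$, and let $t_1<\dots<t_j$ be at least $L$ apart. The function $\sum_{i<j}g\circ f^{t_i-t_j}$ varies by $O(e^{-cL})$ on each plaque, and $\sE e^{\lambda g}\le e^{\lambda^2/2}$. By induction,
\[
\int\exp\Bigl(\lambda\sum_{i\le j}g\circ f^{t_i}\Bigr)dm\le\exp\bigl(j\lambda^2/2+Cj|\lambda|e^{-cL}\bigr).
\]
Split $\mathcal S$ into residue classes modulo $L$ and apply Markov's inequality. We get $|\sum_{t\in\mathcal S}g\circ f^t|\le\eta n$ outside a set of measure $2L\exp(-c\eta^2n/L)$. Stable boxes are symmetric.

The balanced functions of norm at most $1$ have an $\eta$-net in the supremum norm with at most $\exp(C\eta^{-d/\alpha})$ elements. So, for small $b$ and for $x$ outside a set of measure $Ce^{-n^a}$, the probability measure
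\[
\frac1n\Bigl(\sum_{t\in\mathcal S}\delta_{f^t(x)}+(n-\#\mathcal S)\,m\Bigr)
\]
has defect at most $2\eta$. Now apply Proposition~\ref{pr.rigid}.
\end{proof}

\begin{corollary}\label{co.cells}
For every $a\in(0,1)$ there are $c,C>0$ such that, for $\varphi$ as above and every measurable partition $\mathcal P$ with at most $e^{n^a}$ elements,
\[
\frac1n\sum_{t=1}^n\bigl\|\mathbb E(\varphi\circ f^{-t}\mid\mathcal P)\bigr\|_{L^1}\le Cn^{-c}.
\]
\end{corollary}

\begin{proof}
For each $P\in\mathcal P$, split the times according to the sign of $\int_P\varphi\circ f^{-t}dm$. Proposition~\ref{pr.conc}, with $a'\in(a,1)$, gives
\[
\sum_{t=1}^n\Bigl|\int_P\varphi\circ f^{-t}dm\Bigr|\le Cn^{1-c}m(P)+Cne^{-n^{a'}}.
\]
Sum over $P$.
\end{proof}

\section{Invariant Flag}\label{se.flag}

Let $\cC\subset T^*M$ be the annihilator of $E^s\oplus E^u$, which we identify with the dual of $E^c$. For $\xi\in T^*M$ put $\xi^c=\xi\circ\pi^c\in\cC$. The cotangent lift $F(x,\xi)=(f(x),\xi\circ Df(x)^{-1})$ preserves $\cC$. Holonomies act on $\cC$ by $\xi\mapsto\xi\circ H_{xx'}^{-1}$. We denote this action by $H_{xx'}$ as well. It is equivariant under $F$.

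\subsection{H\"older Regularity}

\begin{lemma}\label{le.holder}
Consider the bundle associated with $\cC$ by a smooth action of the general linear group on a manifold. Every section $\Phi$ of this bundle that is invariant under holonomies is H\"older continuous.
\end{lemma}

\begin{proof}
We work in local H\"older trivialisations of $\cC$. Suppose that $x^{(j)}\to x_*$, and join $x^{(j)}$ to $x_*$ with a bounded number of legs. Along a subsequence these paths converge to a loop at $x_*$. If we append the reverse of this loop, the holonomies tend to the identity. By compactness, any two sufficiently close points $x,x'$ are therefore joined by a path with a bounded number of legs whose holonomy $g$ is as close to the identity as we wish. In particular, $\Phi$ is continuous. Let $\Omega$ be its modulus of continuity.

Suppose that $|x-x'|\le r$. This path can be followed from any point $y\in B(x,Cr)$. Before each stable leg, move a distance $O(r)$ along the unstable leaf to a shadowing point, and then apply Lemma~\ref{le.shadow}(3). Treat unstable legs symmetrically. The new path ends within $O(r)$ of $x$, and its holonomy is $g+O(r^\alpha)$. Doing this three times, starting at $x'$, gives a point $x''$ with
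\[
|x''-x|\le Cr,\qquad \dist(\Phi(x''),g^4\Phi(x))\le Cr^\alpha .
\]
For $g$ close to the identity, $\dist(g^4z,z)\ge2\dist(gz,z)$ uniformly for $z$ in a compact set. As $\Phi(x')=g\Phi(x)$, we obtain $\Omega(r)\le\frac12\Omega(Cr)+Cr^\alpha$. Iteration gives a H\"older bound.
\end{proof}

\subsection{Construction of the Flag}

\begin{proposition}\label{pr.flag}
After replacing $f$ by a lift of an iterate to a connected finite cover, which still satisfies \textup{(A1)--(A3)}, there are H\"older subbundles
\[
0=N_0\subset N_1\subset\dots\subset N_p=N\subset\cC,\qquad p\ge0,
\]
invariant under $F$ and under holonomies, such that:
\begin{enumerate}
\item each $N_i/N_{i-1}$ has a H\"older Euclidean norm that $F$ multiplies by $e^{\tau_i(x)}$, where $\tau_i$ is a H\"older function;
\item the fibres of $\mathbb P(\cC/N)$ carry no family of probability measures that is invariant under holonomies.
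\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $N_0,\dots,N_i$ have been constructed and that (2) fails for $N=N_i$. Fix $x_*$, and let $V$ be the fibre of $\cC/N_i$ at $x_*$. Let $\mathcal H\subset GL(V)$ be the group of holonomies of loops. Let $B\in GL(V)$ be $F$ followed by the holonomy of a path from $f(x_*)$ to $x_*$. Then $B$ normalises $\mathcal H$, so it acts on the nonempty compact convex set of $\mathcal H$-invariant probability measures on $\mathbb P(V)$. It fixes one of them.

Consider the subspaces of least dimension that have positive mass, and among them those of largest mass. They are finite in number, and $\mathcal H$ and $B$ permute them. On each of them the restricted measure gives no mass to proper subspaces. By Furstenberg's lemma \cite[Section~3.2]{Z}, the stabiliser of such a measure in the projective linear group is compact, so it preserves a conformal structure. We thus obtain a finite set of nonzero subspaces with conformal structures, invariant under $\mathcal H$ and $B$. Choose one $\mathcal H$-orbit $\mathcal O_{x_*}$ in this set. Some power $B^s$ preserves it.

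Holonomies carry $\mathcal O_{x_*}$ to well-defined sets $\mathcal O_x$, and $F^s\mathcal O_x=\mathcal O_{f^s(x)}$. By Lemma~\ref{le.holder}, $\mathcal O_x$ is H\"older in $x$. So $\{(x,o):o\in\mathcal O_x\}$ is a finite cover of $M$ to which $f^s$ lifts. The lift is accessible, and the cover is connected, because $\mathcal O_{x_*}$ is a single orbit. On the cover, the subspace $o$ and its conformal structure define $N_{i+1}$ with property (1). The process stops after at most $\dim E^c$ steps.
\end{proof}

Theorem~\ref{th.main} for such a lift implies it for $f$: lift the observables, write $n_j=sn_j'+r_j$ with $0\le r_j<s$, and replace $\varphi_j$ by $\varphi_j\circ f^{r_j}$. From now on we assume that $f$ itself has the flag, and we put $\lambda_i=\int\tau_i\,dm$.

Call a function on $\mathbb P(\cC/N)$ \emph{regular} if it is smooth on the fibres and all its fibre derivatives, including the function itself, are $\alpha$-H\"older.

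\begin{lemma}\label{le.decomp}
If $N\neq\cC$, there is a finite decomposition $1=b_0+\sum_{j\ge1}g_jb_j$ on $\mathbb P(\cC/N)$ with the following properties. All $b_j$ are regular and $|b_0|\le1/20$. For $j\ge1$, the function $g_j$ is balanced, $0\le b_j\le1$, and $b_j$ is invariant under the holonomy between any two points of $\supp g_j$ that lie on the same plaque of the box of $g_j$.
\end{lemma}

\begin{proof}
It suffices to show that the span of such products $gb$ is dense in the continuous functions. Otherwise a nonzero signed measure $W$ annihilates it.

Over a box, use holonomies to obtain coordinates $(s,y,\xi)$, where $y$ labels the plaque, $s$ runs along it and $\xi$ lies in the fibre. Test $W$ against the functions $(g-\zeta\sE g)\,b(y,\xi)$, for Lipschitz $g$ with compact support. This shows that $W=m_y(ds)\,W_0(dy,d\xi)$, where $m_y$ is the conditional measure of $m$ and $W_0$ is a signed measure. The total variation $|W|$ has the same form. So its normalised projection to $M$ has defect zero, and it equals $m$ by Proposition~\ref{pr.rigid}. The conditional measures of $|W|$ on the fibres are then invariant under stable and unstable holonomies on a set of full measure.

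We now use \cite[Theorem~D]{ASV}. Under (A1)--(A3), it states that a measurable section of a continuous bundle with holonomies, invariant under both families on a set of full measure, agrees almost everywhere with a section that is invariant everywhere. The fibre must be refinable, which holds for compact metric spaces. Applied to the bundle of probability measures on the fibres of $\mathbb P(\cC/N)$, this contradicts Proposition~\ref{pr.flag}(2).
\end{proof}

\section{Localisation in Frequency}\label{se.loc}

From now on $\|\cdot\|$ denotes the norm of $L^2(m)$ or the operator norm, and $Uz=z\circ f^{-1}$.

\subsection{Stable Operators}
A \emph{stable operator} has the form
\[
Kz(x)=\int\sk(x,x')z(x')\,dm^s_x(x'),
\]
where $\sk$ is a stable kernel. It is bounded on $L^2$, and its adjoint is a stable operator. Those we construct have kernels supported at distance less than $\varepsilon/4$, so $K^*K$ is a stable operator too. If $K_0$ is a normalised average over small stable discs with a smooth weight, then $P^s=K_0(K_0^*1)^{-1}K_0^*$ is a self-adjoint stable operator with $P^s1=1$ and $\|P^s\|=1$. Define $P^u$ in the same way.

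For $x'\in W^s_\loc(x)$, the difference $|Kz(x)-Kz(x')|$ is at most $C|x-x'|^\alpha$ times the integral of $|z|$ over a stable disc around $x$ of fixed size. Since $f$ contracts stable leaves, any two stable operators satisfy
\begin{equation}\label{eq.nest}
\|K'U^{-l}K-(K'1)\,U^{-l}K\|\le Ce^{-cl},\qquad l\ge0 .
\end{equation}

\subsection{Symbols}
Let $T$ be a large integer. We write $\approx$ for equality up to an error that is $O(T^{-j})$ for every $j$. A uniformly bounded family of real functions $a$ on $T^*M$, depending on $T$, is \emph{admissible} if $a$ vanishes for $|\xi|\le e^{C_0T}$ and, in charts,
\[
\|\partial_\xi^\iota a(\cdot,\xi)\|_\alpha\le C_\iota\,e^{AT(1+|\iota|)}|\xi|^{-|\iota|}\qquad\text{for every multi-index }\iota.
\]
Only finitely many values of $A$ will occur, and none depends on $C_0$. The constant $C_0$ is chosen large in terms of all of them.

Let $\Op(a)$ be the usual quantisation, defined with a finite atlas and normalised by $\Op(1)=I$. Let $a,b$ be admissible, and let $g$ be a bounded function on $M$ with $\|g\|_\alpha\le e^{AT}$. Then
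\begin{equation}\label{eq.calc}
\begin{gathered}
\|\Op(a)\|\le\sup|a|+Ce^{-cT},\qquad \Op(a)^*\approx\Op(a),\qquad\Op(a)\Op(b)\approx\Op(ab),\\
\Op(a)\,g\approx g\Op(a)=\Op(ga),\qquad\Op(a)1\approx0,\\
U^{-l}\Op(a)U^l\approx\Op(a\circ F^l)\quad\text{for }|l|\le T.
\end{gathered}
\end{equation}
Here $g$ acts by multiplication. These rules are standard, and we justify them in Appendix~\ref{se.app}.

\begin{lemma}\label{le.sep}
Let $R$ be a stable operator with kernel $\sk$, and let $a,a'$ be admissible.
\begin{enumerate}
\item If $|\xi\circ\pi^s|\ge e^{-AT}|\xi|$ on $\supp a$, then $R\Op(a)\approx0$.
\item Suppose that $|\xi^c-H_{x'x}\xi'^c|\ge e^{-AT}\max\{|\xi|,|\xi'|\}$ whenever $(x,\xi)\in\supp a$, $(x',\xi')\in\supp a'$ and $(x,x')\in\supp\sk$. Then $\Op(a)^*R\Op(a')\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $a=\sum a_j$ into dyadic pieces with $|\xi|\asymp2^j$. Put $r=2^{-(1-\delta)j}$, with $\delta>0$ small. Let $z=\Op(a_j)z_0$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. Freezing the symbol at a point $x$ gives a function $z_x$ on $T_xM$ whose Fourier transform is supported in $\supp a_j(x,\cdot)$. By the kernel bound \eqref{eq.kernel},
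\[
|z_x(v)|\le e^{CT}(1+2^j|v|)^d\mathcal Mz_0(x),
\]
and, for $|v|\le Cr$,
\begin{equation}\label{eq.freeze}
|z(x+v)|+r^{-\alpha}|z(x+v)-z_x(v)|\le e^{CT}2^{C\delta j}\mathcal Mz_0(x).
\end{equation}
We may first smooth $a_j$ in $x$ at scale $r$. This changes $\Op(a_j)$ by $O(e^{CT}r^\alpha)$, preserves \eqref{eq.freeze} with the same $z_x$, and gives the same bound for $r|\nabla z|$.

We prove (2). Let $z'=\Op(a'_{j'})z_0'$. By symmetry assume that $j'\le j$, so that the same estimates hold for $z'$ with the same $r$. Apply Lemma~\ref{le.average} to $G(y,y')=\overline{z(y)}z'(y')$, and replace $z,z'$ by $z_x,z'_{x'}$ in $\mathcal A_rG$. The function
\[
v\mapsto\overline{z_x(v+v^s)}\,z'_{x'}(H_{xx'}v+w^s),\qquad v\in E^c_x,
\]
has only frequencies of size at least $ce^{-AT}2^j\ge2^{\delta j/2}/r$. The weight is smooth at scale $r$. So the weighted mean is $\mathcal Mz_0(x)\mathcal Mz_0'(x')$ times a factor smaller than any power of $2^{-j}$. By the maximal inequality,
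\[
|\langle Rz',z\rangle|\le e^{CT}2^{C\delta j}r^\theta\|z_0\|\,\|z_0'\|\le e^{CT}2^{-cj}\|z_0\|\,\|z_0'\|
\]
if $\delta$ is small. Sum over $j'\le j$ and $2^{j}\ge ce^{C_0T}$.

For (1), average $z$ over discs of radius $r$ in the stable leaf. By \eqref{eq.freeze} and the H\"older continuity of $\sk$, we may replace it by the weighted mean of $z_{x'}$ over $E^s_{x'}$, with the same errors as above. That mean is small for the same reason as before.
\end{proof}

\subsection{Localisation Lemma}
The next result says that a cutoff which is almost invariant under stable holonomies cannot increase a stable average. The factor $1$ in front of the main term is essential, because the estimate will be iterated.

\begin{lemma}\label{le.loc}
Let $K$ be a stable operator and let $a,a'$ be admissible. Let $0\le b\le1$, with $b$ or $1-b$ admissible, and suppose that $a=ba'$ on $\cC$. Suppose also that, for some $\eta\ge1/T$,
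\[
|b(x,\xi)-b(x',H_{xx'}\xi)|\le\eta
\]
for all $(x,x')$ in the support of the kernel of $K^*K$ and all $\xi\in\cC_x$. Then
\[
\|K\Op(a)P^uz\|\le\|K\Op(a')P^uz\|+C\sqrt\eta\,\|z\|.
\]
\end{lemma}

\begin{proof}
Assume that $\|z\|=1$ and that $1/\eta$ is an integer. Let $\varsigma$ be a cutoff to the thin cone $|\xi-\xi^c|\le e^{-A'T}|\xi|$, with $A'$ large. Where $\varsigma\neq1$, either $\xi\circ\pi^s$ or $\xi\circ\pi^u$ has size at least $ce^{-A'T}|\xi|$. Lemma~\ref{le.sep}(1) and the adjoint of its unstable version give $K\Op(a(1-\varsigma))P^u\approx0$, and likewise for $a'$. On the cone, $|a-ba'|\le e^{-T}$. So we may replace $a'$ by $a'\varsigma$ and $a$ by $ba'\varsigma$.

Take a smooth partition of unity $\sum_i\phi(\cdot-i)=1$ on $\mathbb R$, with $\supp\phi\subset(-1,1)$, and put
\[
y_i=\Op\bigl(\phi(b/\eta-i)\,a'\varsigma\bigr)P^uz,\qquad y_{\ge l}=\sum_{i\ge l}y_i\qquad(0\le i,l\le1/\eta).
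\]
By \eqref{eq.calc},
\[
\sum_i\|y_i\|^2\le C,\qquad y_{\ge0}=\Op(a'\varsigma)P^uz,\qquad\Op(ba'\varsigma)P^uz=\eta\sum_{l=1}^{1/\eta}y_{\ge l}+O(\eta).
\]
If $|i-i'|\ge5$, the values of $b$ on the supports of the two symbols differ by at least $3\eta$. By the hypothesis on $b$ and the bound on $\partial_\xi b$, these supports are separated as in Lemma~\ref{le.sep}(2), with $R=K^*K$. Hence $\langle Ky_i,Ky_{i'}\rangle\approx0$. Expanding $\|Ky_{\ge0}\|^2$ gives
\[
\|Ky_{\ge l}\|^2\le\|Ky_{\ge0}\|^2+C\sum_{|i-l|\le5}\|y_i\|^2+CT^{-1}.
\]
Average over $l$ and use convexity. We obtain $\|K\eta\sum_ly_{\ge l}\|^2\le\|Ky_{\ge0}\|^2+C\eta$.
\end{proof}

\section{High Frequencies}\label{se.high}

Fix $\Lambda\ge1$ with $\|F^{\pm1}\|\le e^\Lambda$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $[-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
\[
d_i(\xi)=\dist(\xi^c,N_{i-1}),\qquad 1\le i\le p+1.
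\]
Under $F$, and under the holonomy along a local leaf, each $\log d_i$ changes by a bounded amount.

\subsection{Away from the Flag}
Define the admissible symbols
\[
\chi_0=\vartheta\Bigl(\frac{\log|\xi|}T-3C_0\Bigr),\qquad
\chi=\chi_0\cdot\vartheta\Bigl(\frac1T\log\frac{d_{p+1}(\xi)}{|\xi|}+6(p+1)\Lambda\Bigr).
\]
Let $\tilde\chi$ be obtained by adding $1$ to both arguments of $\vartheta$, so that $\tilde\chi=1$ on $\supp\chi$. Both $\chi$ and $\tilde\chi$ change by $O(1/T)$ under $F$ and, on $\cC$, under local holonomies. In particular, $X=\Op(\chi)$ satisfies
\begin{equation}\label{eq.commute}
\|U^lX-XU^l\|\le C|l|/T .
\end{equation}

\begin{proposition}\label{pr.away}
For $k_0=\lfloor\sqrt T\rfloor$, we have $\|P^sXU^{k_0}P^u\|\le CT^{-1/4}$.
\end{proposition}

\begin{proof}
If $N=\cC$, then $\chi=0$. Otherwise put
\[
\rho(k)=\max_{k\le k'\le k_0}\max\bigl\{\|P^sXU^{k'}P^u\|,\ \|P^uXU^{-k'}P^s\|\bigr\}.
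\]
Let $L=\lceil\log^2T\rceil$ and let $J$ be a large constant. We claim that
\begin{equation}\label{eq.rec}
\rho(3k)\le\tfrac12\rho(k)+CT^{-1/2}\qquad\text{for }(J+1)L\le k\le k_0/3 .
\end{equation}
Since $\rho$ is bounded and $\log2/\log3>1/2$, iteration of \eqref{eq.rec} proves the proposition. In the rest of the proof we omit errors that are $O(T^{-1/2})$.

Let $3k\le k'\le k_0$ and let $z,z'$ be unit vectors. Put $u_t=U^tP^uz$ and $w_t=U^{t-k'}P^sz'$. By \eqref{eq.nest}, $u_t\approx P^uu_t$ and $w_t\approx P^sw_t$ for $k\le t\le k'-k$. Put $t_i=k+iL$. By \eqref{eq.commute} and Lemma~\ref{le.decomp},
\begin{equation}\label{eq.split}
\langle P^sXU^{k'}P^uz,z'\rangle=\frac1J\sum_{i=1}^J\Bigl(\langle\Op(b_0\chi)u_{t_i},w_{t_i}\rangle+\sum_{j\ge1}\langle\Op(g_jb_j\chi)u_{t_i},w_{t_i}\rangle\Bigr).
\end{equation}

\emph{Stable terms.} Let $g=g_j$ be balanced in a stable box and put $Kz=\zeta\,\sE(gz)$. This is a stable operator with $K1=0$ and $K^*1=g$. By \eqref{eq.nest}, $gw_{t_i}\approx K^*w_{t_i}$. So Lemma~\ref{le.loc}, with $b=b_j\tilde\chi$ and $\eta=C/T$, gives
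\[
|\langle\Op(gb_j\chi)u_{t_i},w_{t_i}\rangle|\le\|K\Op(b_j\chi)u_{t_i}\|\le\|KXu_{t_i}\|.
\]
By \eqref{eq.commute} and the adjoint of \eqref{eq.nest}, $KXu_{t_i}=KU^{iL}y$, where $y=P^sXu_k$ has norm at most $\rho(k)$. As $K1=0$, \eqref{eq.nest} also gives $(KU^{iL})(KU^{i'L})^*\approx0$ for $i\ne i'$. Hence $\sum_i\|KU^{iL}y\|^2\le C\|y\|^2$, with $C$ independent of $J$. So this term contributes at most $C\rho(k)/\sqrt J$ to \eqref{eq.split}.

\emph{Unstable terms.} Move the operator to $w_{t_i}$ and reverse time. The same argument applies with $y=P^uXw_{t_{J+1}}$. Its norm is at most $\rho(k)$, because $k'-t_{J+1}\ge k$.

\emph{The remainder.} By \eqref{eq.calc}, and since $\chi\circ F^L=\chi+O(L/T)$,
\[
|\langle\Op(b_0\chi)u_{t_i},w_{t_i}\rangle|\le\|P^s\Op((b_0\circ F^L)\chi)u_{t_i-L}\|.
\]
Write $b_0\circ F^L=b/10-1/20$, where $0\le b\le1$. By equivariance, $b$ changes by $O(e^{-cL})$ under local stable holonomies. Lemma~\ref{le.loc}, applied with $b\tilde\chi$, bounds the right side by $\frac3{20}\|P^sXu_{t_i-L}\|\le\frac3{20}\rho(k)$.

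For large $J$, these estimates bound \eqref{eq.split} by $\rho(k)/2$. The other norm in the definition of $\rho$ is symmetric, so \eqref{eq.rec} follows.
\end{proof}

\subsection{Near the Flag}
By Proposition~\ref{pr.conc} there is $c_1\in(0,1/2]$ such that, with $\Delta=T^{1-c_1}$ and for every $l\le T$,
\begin{equation}\label{eq.bad}
m\{\mathcal D_l\ge\Delta/4\}\approx0,\qquad\text{where }\mathcal D_l=\max_i\Bigl|\sum_{t<l}\tau_i\circ f^t-l\lambda_i\Bigr|.
\end{equation}
For $I\subset\{1,\dots,p+1\}$, put
\[
h_i=\log d_i+6i\Lambda T,\qquad h_I=\tfrac12\log\sum_{i\in I}e^{2h_i},\qquad h=h_{\{1,\dots,p+1\}}.
\]
Thus $h_I=\max_{i\in I}h_i+O(1)$. From the definition of $\chi$,
\begin{equation}\label{eq.top}
\xi\in\cC,\quad\chi_0(\xi)=1,\quad\chi(\xi)\ne1\qquad\Longrightarrow\qquad h_{p+1}(\xi)\le h(\xi)-6\Lambda T .
\end{equation}
Let $\varsigma_0$ be a fixed conic cutoff, equal to $1$ near $\cC$ and supported in $|\xi^c|\ge|\xi|/2$. For $I\subset\{1,\dots,p\}$ and $D\ge5C_0T$, define
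\[
a^T_{I,D}=\vartheta\Bigl(\frac{h_I-h}\Delta+1\Bigr)\,\vartheta\Bigl(\frac{h-D}\Delta\Bigr)\,\varsigma_0 .
\]
This symbol is admissible, and on $\cC$ it changes by $O(1/\Delta)$ under local holonomies. It selects the large covectors whose dominant index lies in $I$. It vanishes if $I$ is empty.

\begin{lemma}\label{le.ray}
Let $I=\{i:\lambda_i\le0\}$ or $I=\{i:\lambda_i<0\}$, and let $T/2\le l\le T$. Suppose that $\mathcal D_l(x)\le\Delta/2$, $\xi\in\cC_x$, $\chi(\xi)\ne1$ and $F^l\xi\in\supp a^T_{I,D}$. Then, for large $T$,
\[
h_j(\xi)\le h(\xi)-cT\quad\text{for all }j\notin I,\qquad h(\xi)\ge D-5\Delta-l\max_{i\in I}\lambda_i .
\]
\end{lemma}

\begin{proof}
Primes denote values at $F^l\xi$. Each of $h_j$ and $h$ changes by at most $\Lambda T$. Since $C_0$ is large, $\chi_0(\xi)=1$ and \eqref{eq.top} applies.

Say that $j$ is \emph{near the top} if $h_j\ge h-3\Lambda T$. Then $j\le p$ and $d_{j+1}\le e^{-3\Lambda T}d_j$. Write $\xi=\xi_1+\xi_2$, with $\xi_1\in N_j$ and $|\xi_2|=d_{j+1}$. We have $|F^l\xi_2|\le e^{-2\Lambda T}d_j$ and $d_j(F^l\xi_1)\ge\frac12e^{-\Lambda T}d_j$. So Proposition~\ref{pr.flag}(1) gives
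\[
|h_j'-h_j-l\lambda_j|\le\Delta .
\]
There is $i\in I$ with $h_i'\ge h'-3\Delta$, and this $i$ is near the top. So, for every $j$ near the top,
\[
h_j+l\lambda_j-\Delta\le h'\le h_i+l\lambda_i+4\Delta\le h+l\lambda_i+4\Delta .
\]
If $j\notin I$, then $\lambda_j-\lambda_i\ge c$, which gives the first claim. The second follows from $h'\ge D-\Delta$.
\end{proof}

A \emph{past product} is a function $\Phi=\prod_j\varphi_j\circ f^{-t_j}$ with at most $\ell$ factors, where $\|\varphi_j\|_\alpha\le1$ and $t_j\ge2\sqrt T$.

\begin{proposition}\label{pr.near}
The following hold for large $T$.
\begin{enumerate}
\item If $I=\{i:\lambda_i\le0\}$, $\|\varphi\|_\alpha\le1$, $t\ge T$ and $D\ge5C_0T+5\Delta t/T$, then
\[
\|P^s\Op(a^T_{I,D})U^t\varphi\|\le C\,t\,T^{-5/4}.
\]
\item If $I=\{i:\lambda_i<0\}$, $\Phi$ is a past product and $D\ge5C_0T$, then
\[
\|P^s\Op(a^T_{I,D})\Phi\|\le CT^{-1/4}.
\]
\end{enumerate}
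\end{proposition}

\begin{proof}
We first move one step into the past. Let $a=a^T_{I,D}$ and let $\Phi$ be a past product. Let $l\in[T/2,T]$ satisfy $|l-t_j|\ge4\sqrt T$ for all $j$. Write $\Phi=\Phi_1\cdot U^l\Phi_2$, where $\Phi_1$ collects the factors with $t_j<l$. Suppose that $a'=a^{T'}_{I,D'}$, with $T\le T'\le2T$, equals $1$ at every $\xi$ that satisfies the hypotheses of Lemma~\ref{le.ray}. We claim that
\begin{equation}\label{eq.step}
\|P^s\Op(a)\Phi\|\le\|P^s\Op(a')\Phi_2\|+CT^{-1/4}.
\end{equation}

Let $g:M\to[0,1]$ equal $1$ where $\mathcal D_l\ge\Delta/2$ and $0$ where $\mathcal D_l\le\Delta/4$, with $\|g\|_\alpha\le e^{CT}$. Put
\[
\tilde a=a'+(1-a')\chi+(1-a')(1-\chi)\chi_0\,g .
\]
Then $\tilde a\circ F^{-l}=1$ on $\cC\cap\supp a$. Since $\Phi\approx P^u\Phi$, Lemma~\ref{le.loc} with $b=a$, followed by \eqref{eq.calc}, gives
\[
\|P^s\Op(a)\Phi\|\le\|P^s\Phi_1U^l\Op(\tilde a)\Phi_2\|+C\Delta^{-1/2}.
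\]
The function $\Phi_1\circ f^l$ varies by $O(e^{-c\sqrt T})$ on local stable leaves. So, as in \eqref{eq.nest}, $P^s\Phi_1U^l\approx P^s\Phi_1U^lP^s$. As $|\Phi_1|\le1$, it remains to estimate $\|P^s\Op(\tilde a)\Phi_2\|$.

The first term of $\tilde a$ gives the main term in \eqref{eq.step}. By Lemma~\ref{le.loc}, the second contributes at most $\|P^sX\Phi_2\|+C\Delta^{-1/2}$. This is $O(T^{-1/4})$ by Proposition~\ref{pr.away}, because $\Phi_2\approx U^{k_0}P^uU^{-k_0}\Phi_2$. The third contributes $O(\|g\Phi_2\|)\approx0$, by \eqref{eq.calc} and \eqref{eq.bad}. This proves \eqref{eq.step}.

(1) If $t\ge2T$, take $l=T$ and $a'=a^T_{I,D-5\Delta}$, which is allowed by Lemma~\ref{le.ray}. Repeat this at most $t/T$ times, until $T\le t<2T$. At that point $\|U^t\varphi\|_\alpha\le e^{CT}$, so the remaining term is $\approx0$ by \eqref{eq.calc}.

(2) A suitable $l$ exists once $T$ is large in terms of $\ell$. Lemma~\ref{le.ray} now gives $h\ge D+cT$, and $h_j\le h-cT$ for $j\notin I$. Let $T'=\lceil(1+c')T\rceil$. Replacing $T$ by $T'$ changes each $h_i$, and the threshold $5C_0T$, by $O(c'T)$. So for small $c'$ we may take $a'=a^{T'}_{I,5C_0T'}$. The function $\Phi_2$ is a past product for $T'$, and we repeat the step with $T'$ in place of $T$. After finitely many steps the product is empty, and $\Op(a')1\approx0$. The errors in \eqref{eq.step} form a geometric series with sum $O(T^{-1/4})$.
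\end{proof}

\section{Decay of Correlations}\label{se.DC}

Here we prove Theorem~\ref{th.main}. We may assume that $m(\varphi_0)=0$, that $\|\varphi_j\|_\alpha\le1$ for all $j$, and that $n$ is large. Put
\[
T=\lfloor n^{9/10}\rfloor,\qquad D=5C_0T+5\Delta n/T,\qquad a_0=\vartheta\Bigl(\frac{\log|\xi|-D}\Delta-1\Bigr).
\]
Note that $D\le Cn^{1-c}$. For an integer $t\in[n/3,2n/3]$, set
\[
u=U^t\varphi_0,\qquad w=\prod_{j=1}^\ell\varphi_j\circ f^{n_j-t}.
\]
The correlation to be estimated equals
\[
\langle u,w\rangle=\underbrace{\langle\Op(1-a_0)u,w\rangle}_{\text{Low Frequency Term}}+\underbrace{\langle\Op(a_0)u,w\rangle}_{\text{High Frequency Term}} .
\]
The left side does not depend on $t$, so we are free to choose $t$.

\subsection{Low Frequency Term}
The operator $\Op(1-a_0)$ has bounded norm, and its kernel has Lipschitz constant at most $e^{CD}$. Take a partition $\mathcal P$ into at most $e^{C''D}$ sets of diameter at most $e^{-C'D}$, with $C'$ large. Then
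\[
\Op(1-a_0)u\approx\Op(1-a_0)\,\mathbb E(u\mid\mathcal P).
\]
By Corollary~\ref{co.cells}, we can choose $t\in[n/3,2n/3]$ with $\|\mathbb E(u\mid\mathcal P)\|_{L^1}\le Cn^{-c}$. Since $|u|,|w|\le1$, the low frequency term is then $O(n^{-c/2})$. This exponent does not depend on $\ell$.

\subsection{High Frequency Term}
Let $a_-$ and $a_+$ be the symbols $a^T_{I,D}$ for $I=\{i:\lambda_i\le0\}$ and $I=\{i:\lambda_i>0\}$. For $f^{-1}$ the flag is the same, the numbers $\lambda_i$ change sign, and $w$ is a past product. Apply Proposition~\ref{pr.near}(1) to $f$, Proposition~\ref{pr.near}(2) to $f^{-1}$, and Proposition~\ref{pr.away}. They give
\begin{equation}\label{eq.three}
\|P^s\Op(a_-)u\|+\|P^u\Op(a_+)w\|+\|P^sXu\|\le CnT^{-5/4}\le Cn^{-1/8}.
\end{equation}
Write
\[
a_0=a_0a_-+a_0(1-a_-)a_++a_0(1-a_-)(1-a_+).
\]
On $\cC\cap\supp a_0$ we have $h\ge D$ and $\chi_0=1$. Consider there an index $i$ for which $h_i$ is largest. If $i\le p$, then $a_-=1$ or $a_+=1$. If $i=p+1$, then $\chi=1$ by \eqref{eq.top}. So, on $\cC$, the third summand is unchanged when it is multiplied by $\chi$.

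We have $u\approx P^uu$ and $w\approx P^sw$. Apply Lemma~\ref{le.loc} to the first and third summands. For the second, move the operator to $w$ and apply the unstable version of that lemma. Up to $O(\Delta^{-1/2})$, the three contributions are bounded by the three norms in \eqref{eq.three}. So the high frequency term is $O(n^{-1/8})$. This completes the proof of Theorem~\ref{th.main}. \qed

\part{Applications}\label{part.app}

\section{Conservative Skew-Products}

Let $\mathsf A:\mathsf M\to\mathsf M$ be a $C^2$ volume preserving Anosov diffeomorphism, with $\|D\mathsf A|E^s\|\le\lambda$ and $\|D\mathsf A^{-1}|E^u\|\le\lambda$ for some $\lambda<1$. Let $\mathsf X$ be a closed connected manifold of any dimension. Consider a $C^2$ skew-product
\[
f(\omega,x)=\bigl(\mathsf A(\omega),g_\omega(x)\bigr),\qquad(\omega,x)\in\mathsf M\times\mathsf X,
\]
where the maps $g_\omega$ are diffeomorphisms that preserve a fixed smooth volume on $\mathsf X$.

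\begin{maincorollary}
Assume that $\Lip(g_\omega^{\pm1})\le L$ for all $\omega$, with $\lambda L^2<1$. If $f$ is accessible, then it has polynomial decay of correlations and is polynomially mixing of all orders.
\end{maincorollary}

\begin{proof}
By the cone criterion, $f$ is partially hyperbolic with centre tangent to the fibres. Its strong bundles project isomorphically onto those of $\mathsf A$. In an adapted metric, (A1) and (A2) hold with $\nu=\hat\nu$ slightly larger than $\lambda$ and $\gamma=\hat\gamma$ slightly smaller than $1/L$. Apply Theorem~\ref{th.main} and Corollary~\ref{co.main}.
\end{proof}

Here $\Lip(g_\omega)\ge1$ for every $\omega$, so the average contraction condition of~\cite{AB} never holds. The fibre maps need not be isometries, and the fibre exponents may vanish or have both signs.

\section{Typical Centre Bunched Diffeomorphisms}

For $r\ge2$, let $\mathcal U^r$ be the set of $C^r$ volume preserving diffeomorphisms of $M$ that satisfy (A1) and (A2).

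\begin{maincorollary}
The conclusions of Theorem~\ref{th.main} and Corollary~\ref{co.main} hold on a $C^1$ open and $C^1$ dense subset of $\mathcal U^r$. Among the diffeomorphisms with one-dimensional centre, they hold on a $C^1$ open and $C^r$ dense subset.
\end{maincorollary}

\begin{proof}
The set $\mathcal U^r$ is $C^1$ open. By Dolgopyat and Wilkinson~\cite{DW}, accessibility holds on a $C^1$ open and dense set of volume preserving partially hyperbolic $C^r$ diffeomorphisms. When the centre is one-dimensional, (A2) is automatic, and accessibility is $C^1$ open and $C^r$ dense by~\cite{HHU}.
\end{proof}

\appendix
\section{The Symbol Calculus}\label{se.app}

We justify \eqref{eq.calc}, since our symbols are only H\"older in $x$ and $f$ is only $C^2$. Split an admissible symbol into dyadic pieces $a_j$. In a chart, and up to smooth cutoffs, $\Op(a_j)$ has kernel $\check a_j(x,x-y)$, where $\check a_j$ is the inverse Fourier transform in $\xi$. Integration by parts gives
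\begin{equation}\label{eq.kernel}
\|\check a_j(\cdot,v)\|_\alpha+2^{-j}\|\nabla_v\check a_j(\cdot,v)\|_\alpha\le e^{CT}\,2^{jd}\,(1+2^j|v|)^{-d-3},
\end{equation}
where $C$ depends on $A$ but not on $C_0$. By Schur's test, each of the following changes alters the operator by $O(e^{CT}2^{-\alpha j})$:
\begin{itemize}
\item replacing $x$ by $y$ in the first argument of $\check a_j$, or in a factor of H\"older norm at most $e^{CT}$;
\item replacing a change of variables by its derivative at $x$, when the change of variables and its inverse have $C^2$ norm at most $e^{CT}$.
\end{itemize}
Only indices with $2^j\ge ce^{C_0T}$ occur, so the sum of these errors is $O(e^{(C-\alpha C_0)T})$. This proves independence of the charts, the formula for the adjoint, the commutation with $g$, and the formula for conjugation by $U^l$. It also gives $\Op(a)1\approx0$, because $\int\check a_j(x,v)\,dv=0$.

For the product, evaluate the symbol $b$ at $y$. The composition then has kernel
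\[
(2\pi)^{-d}\int e^{i(x-y)\cdot\xi}\,a(x,\xi)\,b(y,\xi)\,d\xi,
\]
and on each dyadic piece we replace $b(y,\xi)$ by $b(x,\xi)$. The same computation shows that the dyadic pieces are almost orthogonal. This gives the preliminary bound $\|\Op(a)\|\le e^{CT}$, which is enough to control the errors in products.

Finally, put $s_0=\sup a^2+e^{-T}$ and $s=(s_0-a^2)^{1/2}$. Then $s$ is a constant plus an admissible symbol, and
\[
\Op(a)^*\Op(a)+\Op(s)^*\Op(s)=s_0+O(e^{-T}).
\]
This gives the bound on $\|\Op(a)\|$ in \eqref{eq.calc}.

\end{document}
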